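\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{rem}[df]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{lm}[df]{Lemma}
\newtheorem{co}[df]{Corollary}

\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathbf 1}
\newcommand{\im}{\mathbf i}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\numberwithin{equation}{section}

\title{Modular invariance of unitary vertex operator algebras without regularity}
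\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}
\maketitle

\begin{abstract}
Let $V$ be a strongly local unitary vertex operator algebra whose character converges on the upper half plane. Neither rationality nor $C_2$-cofiniteness is assumed. We prove that $\tau\mapsto-1/\tau$ transforms the trace functions of the vacuum module into the trace functions of a positive trace on unitary $V$-modules. We deduce Cardy's bound on the growth of $V$, and the Krauel-Miyamoto theorem for regular subalgebras of non-regular unitary VOAs.
\end{abstract}

\section{Introduction}

In \cite{Zhu96}, Zhu proved that the trace functions of a CFT-type, self-dual, and regular vertex operator algebra (VOA) $V$ satisfy
\begin{align}
Z_V(v,-1/\tau)=\tau^k\sum_i S_{0,i}\,Z_{W_i}(v,\tau),\label{zhu}
\end{align}
where $v$ has weight $k$ and $W_i$ runs through the irreducible modules. By \cite{Hua08}, no $S_{0,i}$ vanishes. So all modules can be recovered from the vacuum module. This fact underlies the theorem of Krauel-Miyamoto \cite{KM15}: if $V=V^{cc}$ is a subalgebra of $U$, and if $U$, $V$, and the commutant $V^c$ are VOAs of the above kind, then every irreducible $V$-module occurs in a $U$-module. Gui \cite{Gui20} proved the corresponding theorem for intertwining operators, using a fusion relation that plays the role of \eqref{zhu}. These results were aimed at unitarity and at the comparison with conformal nets. For regular unitary VOAs, that program has now been carried out in \cite{OAI26}.

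Many unitary VOAs are not regular, and for them the sum in \eqref{zhu} is expected to become an integral. For instance, the vacuum character of the Virasoro VOA with $c=1+6(b+b^{-1})^2>1$ is transformed into
\begin{align*}
4\sqrt2\int_0^\infty\sinh(2\pi bP)\sinh(2\pi P/b)\,\frac{q^{P^2}}{\eta(\tau)}\,dP\qquad(q=e^{2\pi\im\tau}),
\end{align*}
a positive integral of characters of unitary modules \cite{ZZ01}. Such formulas have been obtained model by model from explicit characters; see for example \cite{CR13}. In the general theory of conformal nets, modularity has instead been taken as a hypothesis \cite{KL05}. We know of no version of \eqref{zhu} for general non-regular unitary VOAs, even for $v=\id$.

In this paper we prove such a version (theorem \ref{main}). Let $V$ be a simple unitary VOA which is strongly local in the sense of \cite{CKLW18} and whose character converges. Let $g$ be a unitary automorphism, for instance the identity. We construct a positive measure $\mu$ on $[0,\infty)$, unitary $g$-twisted $V$-modules $W_h$, and unit vectors $\xi_h\in W_h$ of weight $h$, such that
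\begin{align*}
Z_g(v,-1/\tau)=\tau^k\int_0^\infty\bk{v_0\xi_h|\xi_h}\,q^{h-c/24}\,d\mu(h).
\end{align*}
Here $Z_g$ is the vacuum trace function with $g$ inserted, and $v_0$ is the zero mode of $v$ on the cylinder. Moreover, the integral is a \textbf{positive trace}: it is cyclic under all modes of $V$ (definition \ref{deftr}). Thus it is the analogue for $V$ of the Plancherel trace of a group. The class of VOAs covered is wide. Every conformal net comes from a strongly local VOA \cite{HT26}, strong locality passes to unitary subalgebras and tensor products, and it is conjectured to hold for all simple unitary VOAs \cite{CKLW18}.

We give two applications. First, the effective central charge of $V$ exists and is at most $c$; in fact $\dim V(n)\leq Ce^{2\pi\sqrt{cn/6}}$ (corollary \ref{cardy}). Second, in the unitary setting the Krauel-Miyamoto theorem holds with no regularity assumption on $U$ or $V^c$ (corollary \ref{km}).

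Zhu's proof rests on differential equations which come from $C_2$-cofiniteness. We replace them by an inequality: the trace over the vacuum module is reflection positive across a \emph{spatial} cut of the circle (proposition \ref{rp}). For spin systems, positivity of this type goes back to \cite{FILS78}; see also \cite{JL17}. In our case it follows from Borchers' theorem and from the hyperfiniteness of local algebras. The relation between $e^{-sL_0}$ and modular operators was exploited earlier, for a different purpose, in \cite{BDL07}. The modules are then obtained by a reconstruction in the manner of Osterwalder-Schrader \cite{OS73}.

Two limitations should be stated. We do not show that the weight spaces of the $W_h$ are finite dimensional, so we do not claim that the trace always decomposes into traces of ordinary irreducible modules. Nor do we extend the theorem of \cite{Gui20} on intertwining operators.

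\section{Unitary modules and trace functions}

Let $V=\bigoplus_{n\geq0}V(n)$ be a simple unitary VOA, $V\neq\Cbb\id$, with conformal vector $\nu$, central charge $c$, PCT operator $\theta$, and Hilbert space completion $\cH$. We refer to \cite{CKLW18} for these notions. Inner products are linear in the first variable. We fix a unitary automorphism $g$ of $V$; it commutes with $\theta$. Throughout we assume:
\begin{itemize}
\item[(A)] $V$ is strongly local. That is, its vertex operators satisfy polynomial energy bounds, and the von Neumann algebras generated by vertex operators smeared in disjoint intervals commute.
\item[(B)] $\Tr_Ve^{-\beta L_0}<\infty$ for all $\beta>0$.
\end{itemize}
Condition (B) is needed for the trace functions to be defined. It holds, for example, for all subalgebras of strongly finitely generated VOAs.

We work on the cylinder. The change of coordinate $z\mapsto e^z-1$ is implemented by an operator $R=\exp(\sum_{n>0}a_nL_n)$ with $a_n\in\Rbb$, which satisfies
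\begin{gather*}
RY(v,z)R^{-1}=Y(e^{zL_0}Rv,e^z-1),\qquad R\nu=\nu-\tfrac c{24}\id,\qquad e^{L_1}(-1)^{L_0}R=R(-1)^{L_0}.
\end{gather*}
See \cite{Zhu96} section 4.2. The last identity expresses that $x\mapsto(1+x)^{-1}-1$ becomes $z\mapsto-z$ when $x=e^z-1$. If $W$ is a weak $g$-twisted module, we set
\begin{align*}
\phi(v,z)=Y_W(e^{zL_0}Rv,e^z)=\sum_mv_me^{-mz}.
\end{align*}
Our convention is that $m\in\alpha+\Zbb$ when $gv=e^{-2\pi\im\alpha}v$. Then $[L_0,v_m]=-mv_m$ and $\nu_m=L_m-\frac c{24}\delta_{m,0}$.

The axioms of a twisted module can be put in the form of locality and the $n$-th product identity \cite{Bak16}. After the invertible change of variables above, they say the following. Each vector is killed by $v_m$ for large $m$, we have $\phi(\id,z)=1$, and for $u,v\in V$ there is $p(x)=(e^x-1)^N$ such that
\begin{gather}
p(z-w)\phi(u,z)\phi(v,w)=p(z-w)\phi(v,w)\phi(u,z),\label{loc}\\
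p(z-w)\phi(u,z)\phi(v,w)\big|_{z=w+x}=p(x)\,\phi(Y(u,x)v,w).\label{ass}
\end{gather}
We call $W$ \textbf{unitary} if $L_0$ is diagonalizable with non-negative eigenvalues, and $W$ has an inner product for which
\begin{align}
v_m^*=(\tilde v)_{-m},\qquad \tilde v:=(-1)^{L_0}\theta v.\label{star}
\end{align}
By the last property of $R$, this is the usual invariance of the inner product. The weight spaces are allowed to be infinite dimensional.

Let $\fA$ be the free unital algebra on symbols $v_m$, linear in $v$, where $v$ lies in an eigenspace of $g$ and $m\in\alpha+\Zbb$ as above. It is a $*$-algebra by \eqref{star}, it has countable dimension, and it acts on every $g$-twisted module. We give $v_m$ degree $-m$ and write $\fA(d)$ for the subspace of degree $d$.

\begin{df}\label{deftr}
A \textbf{positive trace} on the unitary $g$-twisted $V$-modules consists of a locally finite positive Borel measure $\mu$ on $[0,\infty)$ and, for $\mu$-almost every $h$, a unitary $g$-twisted module $W_h$ with a unit vector $\xi_h$ of weight $h$. We require that $h\mapsto\bk{x\xi_h|\xi_h}$ be locally integrable for each $x\in\fA(0)$, and that the expression
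\begin{align*}
\tr\big(xf(L_0)\big):=\int\bk{x\xi_h|\xi_h}f(h)\,d\mu(h)
\end{align*}
satisfy
\begin{align}
\tr\big(xyf(L_0)\big)=\tr\big(yxf(L_0+d)\big)\label{cyc}
\end{align}
for all $x\in\fA(d)$, $y\in\fA(-d)$, and all bounded Borel functions $f$ of compact support.
\end{df}

For example, the usual trace over an ordinary unitary module $W$ is a positive trace. Take $\mu=\sum_h\dim W(h)\,\delta_h$, let $W_h$ be the sum of $\dim W(h)$ copies of $W$, and let $\xi_h$ be the normalized tuple formed by an orthonormal basis of $W(h)$.

The trace functions of the vacuum module are
\begin{align*}
Z_g(v,\tau)=\Tr_V\big(v_0\,g\,q^{L_0-c/24}\big)\qquad(\ima\tau>0).
\end{align*}
More generally, for $\re\beta>0$ we set
\begin{align*}
F_\beta(v_1,z_1;\dots;v_n,z_n)=\Tr_V\big(\phi(v_1,z_1)\cdots\phi(v_n,z_n)\,g\,e^{-\beta\nu_0}\big).
\end{align*}
In these two formulas the fields are those of the untwisted module $V$. The next proposition is familiar from \cite{Zhu96,DLM00}. We include a proof that uses no cofiniteness.

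\begin{pp}\label{torus}
$F_\beta$ converges absolutely when $\re z_1>\dots>\re z_n>\re(z_1-\beta)$. It extends to a meromorphic function of $(\beta,z_1,\dots,z_n)$ with poles only where $z_i-z_j\in2\pi\im\Zbb+\beta\Zbb$. This function has the following properties.

(a) It is symmetric in the pairs $(v_j,z_j)$ and invariant under simultaneous translation of the $z_j$.

(b) It has period $2\pi\im$ in each $z_j$. Replacing $z_j$ by $z_j+\beta$ has the same effect as replacing $v_j$ by $gv_j$.

(c) Its Laurent expansion at $z_1=z_2$ is $F_\beta(Y(v_1,z_1-z_2)v_2,z_2;\dots)$.
\end{pp}

\begin{proof}
By the energy bounds, the block of $\phi(v_j,0)$ between two weight spaces has norm bounded by a polynomial in the two weights. Together with (B), this gives the convergence.

Multiply the series by $\prod_{i<j}p(z_i-z_j)$, with $N$ large. By \eqref{loc}, the resulting Laurent series does not depend on the order of the fields. So it converges absolutely on the $n!$ regions obtained by permuting the $z_j$. Hence it converges on their convex hull
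\begin{align*}
D=\{|\re(z_i-z_j)|<\re\beta\text{ for all }i,j\}.
\end{align*}
This continues $F_\beta$ to $D$. There (a) and the period $2\pi\im$ are clear, and (c) follows from \eqref{ass}.

The translates of $D$ by $\beta\Zbb^n$ cover $\Cbb^n$, and we extend $F_\beta$ to them by the rule in (b). If $D$ meets its translate by $-(l_1,\dots,l_n)\beta$, then after subtracting a common integer we have $l_j\in\{0,1\}$. The intersection is convex and contains one of the $n!$ regions. On that region the two definitions agree, by the cyclicity of the trace and the relation $ge^{-\beta L_0}\phi(v,z)=\phi(gv,z-\beta)ge^{-\beta L_0}$. So the extension is well defined.
\end{proof}

\section{Reflection positivity of the vacuum trace}

Let $I$ be the upper half of the unit circle, and let $\cM$ be the von Neumann algebra generated by the vertex operators smeared in $I$. The vacuum $\Omega=\id$ is cyclic and separating for $\cM$. Let $\Delta$ and $J$ be its modular operator and modular conjugation. We need two known facts.

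First, $J=\theta$. Indeed, let $u$ be quasi-primary of weight $k$, let $f$ be supported in $I$, and let $j$ be complex conjugation on the circle. By \cite{CKLW18} theorem B.4 and the Bisognano-Wichmann property, $\Delta^{1/2}Y(u,f)\Omega=(-1)^kY(u,f\circ j)\Omega$. Also, $J\Delta^{1/2}Y(u,f)\Omega=Y(u,f)^*\Omega=(-1)^kY(\theta u,\bar f)\Omega$. So $J$ and $\theta$ agree on the vectors $Y(u,f\circ j)\Omega$, which span a dense subspace.

Second, $\cM$ is an infinite tensor product of matrix algebras with respect to faithful states. Indeed, (B) implies the split property \cite{BDL07}. Hence $\cM$ is an injective factor of type III$_1$ \cite{GF93}, and so it is the Araki-Woods factor \cite{Haa87}.

For a finite set $E$, let $\cP_E$ be the closure of the set of matrices $(\Delta^{1/4}x_{ab}\Omega)_{a,b\in E}$, where $(x_{ab})$ is a positive matrix over $\cM$. This is the natural cone of the algebra of $E\times E$ matrices over $\cM$; see \cite{Haa75}. We write $\cP$ when $E$ is a point. The inner product of two elements of $\cP_E$ is non-negative. For any $x_a\in\cM$, the map
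\begin{align}
(\eta_{ab})\mapsto(x_aJx_bJ\eta_{ab})\label{diag}
\end{align}
preserves $\cP_E$. A constant matrix with entry in $\cP$ belongs to $\cP_E$.

We call a bounded operator on $\cH$ \textbf{completely positive} if its entrywise action preserves every $\cP_E$. Such operators are closed under products and strong limits.

\begin{lm}\label{cp}
The operators $g$ and $e^{-sL_0}$ ($s>0$) are completely positive.
\end{lm}

\begin{proof}
Suppose that $T\Delta^{1/4}x\Omega=\Delta^{1/4}\sigma(x)\Omega$ for all $x\in\cM$, where $\sigma$ is a $*$-endomorphism of $\cM$. Then $T$ is completely positive. This applies to $T=g$ with $\sigma=\mathrm{Ad}\,g$.

Let $P$ be one of the positive operators $P_\pm=L_0\pm\frac12(L_1+L_{-1})$. It generates the parabolic M\"obius transformations fixing one endpoint of $I$. So there is a sign $\epsilon$ such that $\sigma_s=\mathrm{Ad}\,e^{\im\epsilon sP}$ maps $\cM$ into itself for all $s\geq0$. Borchers' theorem \cite{Bor92} gives
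\begin{align*}
\Delta^{\im u}\sigma_s(x)\Omega=\exp\big(\im\epsilon se^{-2\pi\epsilon u}P\big)\Delta^{\im u}x\Omega\qquad(u\in\Rbb,\ x\in\cM).
\end{align*}
Both sides extend continuously to the strip $-\frac14\leq\ima u\leq0$ and are holomorphic inside. (On this strip the coefficient of $P$ has non-positive real part.) At $u=-\im/4$ we get $\Delta^{1/4}\sigma_s(x)\Omega=e^{-sP}\Delta^{1/4}x\Omega$. So $e^{-sP_\pm}$ are completely positive.

Finally, $P_++P_-=2L_0$ on $V$, which is a core for $L_0$. By Trotter's formula, $e^{-2sL_0}$ is the strong limit of $(e^{-sP_+/n}e^{-sP_-/n})^n$.
\end{proof}

\begin{lm}\label{trpos}
Let $C_1,\dots,C_n$ be completely positive operators, at least one of trace class. Let $x_{a,j}\in\cM$ for $a\in E$ and $1\leq j\leq n$, and set
\begin{align*}
T_{ab}=x_{a,1}Jx_{b,1}J\,C_1\,x_{a,2}Jx_{b,2}J\,C_2\cdots x_{a,n}Jx_{b,n}J\,C_n.
\end{align*}
Then the matrix $(\Tr\,T_{ab})_{a,b\in E}$ is positive semidefinite.
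\end{lm}

\begin{proof}
By the uniqueness of the standard form \cite{Haa75}, we may identify $\cH$ with an infinite tensor product of Hilbert-Schmidt spaces, compatibly with $\cM$, $J$, and $\cP$. Let $e_{ij}\in\cM$ ($1\leq i,j\leq r$) be matrix units for the product of the first few tensor factors. Let $\eta_{ij}\in\cH$ be the tensor product of the corresponding Hilbert-Schmidt matrix unit with the reference vectors of the remaining factors. Then the $\eta_{ij}$ are orthonormal, $\eta_{11}\in\cP$, and $\eta_{ij}=e_{i1}Je_{j1}J\eta_{11}$. As more factors are included, their spans increase to a dense subspace of $\cH$.

Choose $\lambda_a\in\Cbb$ and set $E'=E\times\{1,\dots,r\}$. Consider the two matrices with rows indexed by $(a,i)$, columns indexed by $(b,j)$, and entries $\eta_{ij}$ and $\lambda_a\bar\lambda_b\eta_{ij}$ respectively. Both lie in $\cP_{E'}$, since they are obtained from the constant matrix $\eta_{11}$ by \eqref{diag}. Applying the $C_j$ and further maps of the form \eqref{diag}, we see that $(\lambda_a\bar\lambda_bT_{ab}\eta_{ij})$ lies in $\cP_{E'}$ too. Therefore
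\begin{align*}
\sum_{a,b}\lambda_a\bar\lambda_b\sum_{i,j}\bk{T_{ab}\eta_{ij}|\eta_{ij}}\geq0.
\end{align*}
Since $T_{ab}$ is of trace class, the inner sum tends to $\Tr\,T_{ab}$ as more factors are included.
\end{proof}

Fix $\beta>0$. By a \textbf{configuration} we mean a list $A=(v_1,z_1;\dots;v_n,z_n)$, where $v_j\in V$, and the $z_j$ are points of the strip $0<\ima z<\pi$ that are distinct modulo $\beta$. Its mirror image is $\bar A=(\theta v_1,\bar z_1;\dots;\theta v_n,\bar z_n)$.

\begin{pp}\label{rp}
For any finite family of configurations $A_a$, the matrix $\big(F_\beta(A_a;\bar A_b)\big)_{a,b}$ is positive semidefinite.
\end{pp}

\begin{proof}
By proposition \ref{torus} and continuity, we may assume that all real parts lie in $(0,\beta)$ and are distinct within each configuration. Let $r_1>\dots>r_n$ be all the real parts that occur. Set $s_j=r_j-r_{j+1}$ for $j<n$, and $s_n=\beta-r_1+r_n$.

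If $A_a$ contains a pair $(v,z)$ with $\re z=r_j$, choose a test function $f\geq0$ on $(0,\pi)$ of integral $1$, and let $X_{a,j}$ be the closure of $\int f(\alpha)\phi(v,\im\alpha)\,d\alpha$. This is a multiple of the smeared operator $Y(Rv,f)$, so it is affiliated with $\cM$. If there is no such pair, let $X_{a,j}=1$. Since $J=\theta$, the operator $JX_{a,j}J$ is the corresponding smearing of $\phi(\theta v,-\im\alpha)$. We claim that
\begin{align*}
K_{ab}=\Tr\big(X_{a,1}JX_{b,1}J\,e^{-s_1L_0}\cdots X_{a,n}JX_{b,n}J\,e^{-s_nL_0}g\big)
\end{align*}
is a positive semidefinite matrix.

Let $X$ be one of the $X_{a,j}$. By the energy bounds and (B), $Xe^{-sL_0}$ and $X^*e^{-sL_0}$ are Hilbert-Schmidt for $s>0$. Set $x^{(l)}=X\,1_{[0,l]}(|X|)\in\cM$. Then
\begin{align*}
x^{(l)}e^{-sL_0}=1_{[0,l]}(|X^*|)\,Xe^{-sL_0},\qquad (x^{(l)})^*e^{-sL_0}=1_{[0,l]}(|X|)\,X^*e^{-sL_0}.
\end{align*}
These converge in Hilbert-Schmidt norm to $Xe^{-sL_0}$ and $X^*e^{-sL_0}$ as $l\to\infty$. Split each $e^{-s_jL_0}$ into two halves. We see that $K_{ab}$ is the limit of the same traces with every $X$ replaced by $x^{(l)}$. So the claim follows from lemmas \ref{cp} and \ref{trpos}.

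Now insert $e^{-\varepsilon L_0}$ between each $X_{a,j}$ and $JX_{b,j}J$, and decrease $s_j$ by $\varepsilon$. The trace is continuous as $\varepsilon\downarrow0$, by the same factorization. For $\varepsilon>0$ it equals $e^{-\beta c/24}$ times a smearing of $F_\beta$ over its region of convergence. The smeared points stay distinct when $\varepsilon\downarrow0$, since they lie in opposite half circles. So $e^{\beta c/24}K_{ab}$ is the smearing of $F_\beta(A_a;\bar A_b)$ over the imaginary parts. Let the test functions tend to point masses.
\end{proof}

\section{The dual channel}

Let $\ima\tau>0$. Set $t=-2\pi\im\tau$ and $\beta=4\pi^2/t$, so that $e^{-t}=q$ and $e^{-\beta}=e^{2\pi\im(-1/\tau)}$. For $v_j\in V(k_j)$ define
\begin{align*}
G_t(v_1,w_1;\dots;v_n,w_n)=\tau^{-k_1-\dots-k_n}F_\beta(v_1,w_1/\tau;\dots;v_n,w_n/\tau),
\end{align*}
and extend multilinearly. Then $G_t$ again has properties (a) and (c) of proposition \ref{torus}. It has period $t$ in each $w_j$, and replacing $w_j$ by $w_j+2\pi\im$ has the same effect as replacing $v_j$ by $gv_j$.

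Hence we can define a linear functional $\omega_t$ on $\fA$ by the Fourier expansion
\begin{align*}
G_t(v_1,w_1;\dots;v_n,w_n)=\sum_{m_1,\dots,m_n}\omega_t\big((v_1)_{m_1}\cdots(v_n)_{m_n}\big)e^{-m_1w_1-\dots-m_nw_n}
\end{align*}
on the region $\re w_1>\dots>\re w_n>\re(w_1-t)$. Each $\omega_t(x)$ is holomorphic for $\re t>0$. If $v\in V(k)$ is fixed by $g$, then
\begin{align}
Z_g(v,-1/\tau)=\tau^k\omega_t(v_0).\label{onept}
\end{align}
We call $r\in\fA$ \textbf{null} if $\omega_t(xry)=0$ for all $x,y\in\fA$ and all $t$.

\begin{pp}\label{omega}
(a) $\omega_t$ vanishes on $\fA(d)$ for $d\neq0$. If $x\in\fA(d)$, then $\omega_t(xy)=e^{-dt}\omega_t(yx)$.

(b) The elements $\id_m-\delta_{m,0}$, $\ [\nu_0,v_m]+mv_m$, and $[\nu_1,\nu_{-1}]-2\nu_0-\frac c{12}$ are null. If $p(x)Y(u,x)v\in V[[x]]$, then the coefficients of the difference of the two sides of \eqref{loc} are null.

(c) $\omega_t(x^*x)\geq0$ for $t>0$.

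(d) $\partial_t\omega_t(x)=-\omega_t(\nu_0x)$.
\end{pp}

\begin{proof}
Part (a) follows from translation invariance and from the period $t$, which moves the first variable to the last position.

(b) Inserting the vacuum does not change $G_t$. A commutator of two adjacent modes is a difference of two contour integrals, hence a residue, which is computed by proposition \ref{torus}-(c). The residues of $Y(\nu,x)v$ and $e^xY(\nu,x)\nu$ are $L_{-1}v$ and $L_{-1}\nu+2\nu+\frac c{12}\id$. Since inserting $L_{-1}v$ amounts to differentiating, this gives the two commutators. Finally, let $(u,z)$ and $(v,w)$ be adjacent insertions. Then $p(z-w)G_t$ is holomorphic across $\re z=\re w$, so its Fourier expansions on the two sides coincide.

(c) For $t>0$ we have $\bar\tau=-\tau$. The map $z\mapsto w=\tau z$ carries the strip $0<\ima z<\pi$ onto $-t/2<\re w<0$, and turns $z\mapsto\bar z$ into $w\mapsto-\bar w$. Also $\bar\tau^{-k}=(-1)^k\tau^{-k}$. So proposition \ref{rp} says that $G_t$ is a positive semidefinite kernel on lists of points in $-t/2<\re w<0$, the mirror image of $(v,w)$ being $(\tilde v,-\bar w)$.

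A word $(v_1)_{m_1}\cdots(v_n)_{m_n}$ is extracted by integrating against $e^{\sum m_jw_j}$ over vertical segments of length $2\pi$, with $0>\re w_1>\dots>\re w_n>-t/2$. The mirror segments with the conjugate integrand extract the adjoint word, placed on the left. Thus $\omega_t(x^*x)$ is the double integral of a positive semidefinite kernel against a complex measure and its conjugate.

(d) We may take $t>0$. Suppose that the points $z_j=w_j/\tau$ lie inside the rectangle with vertices $a$, $a+\beta$, $a+\beta+2\pi\im$, $a+2\pi\im$. The function $f(z)=F_\beta(\nu,z;v_1,z_1;\dots;v_n,z_n)$ is elliptic. The residue theorem for $zf(z)$ gives
\begin{align*}
\frac\beta{2\pi\im}\int_a^{a+2\pi\im}f\,dz-\int_a^{a+\beta}f\,dz=\sum_j(z_j\partial_{z_j}+k_j)F_\beta.
\end{align*}
The first integral inserts $2\pi\im\,\nu_0$ next to $e^{-\beta\nu_0}$, so the first term equals $-\beta\partial_\beta F_\beta$. Put $k=\sum k_j$. Since $1/\tau=\beta/2\pi\im$ and $t\partial_t=-\beta\partial_\beta$, we get, at fixed $w_j$,
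\begin{align*}
t\partial_tG_t&=-\tau^{-k}\Big(\beta\partial_\beta+\sum_j(z_j\partial_{z_j}+k_j)\Big)F_\beta=\tau^{-k}\int_a^{a+\beta}f\,dz\\
&=-\frac t{2\pi\im}\int_{\tau a}^{\tau a+2\pi\im}G_t(\nu,w;v_1,w_1;\dots;v_n,w_n)\,dw.
\end{align*}
Here $\re(\tau a)>\re w_j>\re(\tau a)-t$ for all $j$. Taking Fourier coefficients proves (d).
\end{proof}

\begin{pp}\label{meas}
For each $y\in\fA(0)$ there is a unique locally finite complex measure $\mu_y$ on $\Rbb$ such that
\begin{align*}
\omega_t(y)=\int e^{-t(h-c/24)}\,d\mu_y(h)\qquad(\re t>0),
\end{align*}
with absolute convergence. It depends linearly on $y$ and has the following properties.

(a) $\mu_{\nu_0y}=(h-\frac c{24})\mu_y$. If $x\in\fA(d)$ and $y\in\fA(-d)$, then $\mu_{xy}$ is the translate of $\mu_{yx}$ by $d$.

(b) If $x,y\in\fA(d)$, then $\mu_{x^*x}\geq0$, and for $t>0$
\begin{align*}
\int e^{-t(h-c/24)}\,d|\mu_{y^*x}|\leq\omega_t(x^*x)^{1/2}\,\omega_t(y^*y)^{1/2}.
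\end{align*}

(c) Every $\mu_y$ is absolutely continuous with respect to $\mu:=\mu_1$, and $\mu$ is supported in $[0,\infty)$.
\end{pp}

\begin{proof}
Let $x\in\fA(d)$ and $f(t)=\omega_t(x^*x)$. Fix $t_0>0$. By proposition \ref{omega}-(d), $(-\partial_t)^jf(t_0)=\omega_{t_0}(\nu_0^jx^*x)$. Modulo null elements, $\nu_0$ commutes with $x^*x$. So for any polynomial $Q$,
\begin{align*}
\omega_{t_0}\big(|Q|^2(\nu_0)\,x^*x\big)=\omega_{t_0}\big((xQ(\nu_0))^*xQ(\nu_0)\big)\geq0.
\end{align*}
By Hamburger's theorem, the numbers $(-\partial_t)^jf(t_0)$ are the moments of a positive measure $\sigma$. The Taylor series of $f$ at $t_0$ converges for $|t-t_0|<t_0$. Therefore $\int e^{s|\lambda|}d\sigma(\lambda)<\infty$ for $s<t_0$, and $f(t)=\int e^{-(t-t_0)\lambda}d\sigma(\lambda)$ on this disc.

By the uniqueness of Laplace transforms, $e^{t_0\lambda}d\sigma(\lambda)$ does not depend on $t_0$. Letting $t_0\to\infty$ and shifting $\lambda$ by $c/24$, we obtain a positive measure $\mu_{x^*x}$. For general $y\in\fA(0)$, use $y=\frac14\sum_{l=0}^3\im^{-l}(1+\im^ly)^*(1+\im^ly)$.

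Uniqueness gives linearity and, by proposition \ref{omega}, part (a). For a bounded Borel set $B$, the form $(x,y)\mapsto\mu_{y^*x}(B)$ is positive on $\fA(d)$. So
\begin{align*}
|\mu_{y^*x}(B)|^2\leq\mu_{x^*x}(B)\,\mu_{y^*y}(B).
\end{align*}
Summing over partitions gives (b). Taking $d=0$ and $y=1$ gives the absolute continuity.

Lastly, $\omega_t(\nu_1\nu_{-1})=e^t\omega_t(\nu_{-1}\nu_1)$ and $\nu_{-1}=\nu_1^*$. Hence, for $t>0$,
\begin{align*}
2\int h\,e^{-t(h-c/24)}d\mu(h)=\omega_t([\nu_1,\nu_{-1}])=(e^t-1)\,\omega_t(\nu_1^*\nu_1)\geq0.
\end{align*}
If $\mu$ charged $(-\infty,0)$, then $\int he^{-th}d\mu$ would tend to $-\infty$ as $t\to\infty$. This proves (c).
\end{proof}

\section{Proof of the main result}

\begin{thm}\label{main}
Let $V$ be a simple strongly local unitary VOA with $\Tr_Ve^{-\beta L_0}<\infty$ for all $\beta>0$, and let $g$ be a unitary automorphism of $V$. Then there is a non-zero positive trace $\tr$ on the unitary $g$-twisted $V$-modules such that
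\begin{align*}
Z_g(v,-1/\tau)=\tau^k\,\tr\big(v_0\,q^{L_0-c/24}\big)
\end{align*}
for every $g$-invariant $v\in V(k)$ and every $\tau$ in the upper half plane. More generally, $\omega_t(x)=\tr(xe^{-t(L_0-c/24)})$ for all $x\in\fA(0)$. All these integrals converge absolutely.
\end{thm}

\begin{proof}
Step 1. We construct the spaces $W_h$. Let $\mu$ be as in proposition \ref{meas}. It is non-zero, since $\omega_t(1)=\Tr_V(ge^{-\beta\nu_0})$ does not vanish for large $\beta$.

For $y$ in a countable basis of $\fA(0)$, choose a density $\rho_h(y)$ of $\mu_y$ with respect to $\mu$. Extend $\rho_h$ linearly, and by zero to the other degrees. We claim that the following hold for $\mu$-almost every $h$:
\begin{itemize}
\item[(i)] $\rho_h(1)=1$, and $\rho_h(x^*x)\geq0$ for all $x\in\fA$.
\item[(ii)] $\rho_h$ vanishes on all null elements, and $\rho_h(\nu_0y)=(h-\frac c{24})\rho_h(y)$ for all $y$.
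\item[(iii)] $\rho_h(x^*x)=0$ whenever $x\in\fA(-d)$ and $d>h$.
\end{itemize}
Each statement needs to be checked only on a countable set of elements. (For positivity, take the $\mathbb Q(\im)$-span of a homogeneous basis and use continuity.) For a fixed element, (i) and (ii) follow from proposition \ref{meas}. For (iii), note that $\mu_{x^*x}$ is the translate of $\mu_{xx^*}$ by $d$, so it is supported in $[d,\infty)$.

Let $W_h$ be the quotient of $\fA$ by the kernel of the form $\bk{x|y}=\rho_h(y^*x)$, and let $\xi_h$ be the class of $1$. Then $\fA$ acts on $W_h$ by a $*$-representation in which null elements act as zero. The operator $L_0=\nu_0+c/24$ acts on $\fA(d)\xi_h$ as the scalar $h+d$. By (iii), all these weights are non-negative. So each vector is killed by $v_m$ for large $m$. By proposition \ref{omega}-(b), we also have $\phi(\id,z)=1$ and \eqref{loc} on $W_h$.

Step 2. We prove \eqref{ass}. Fix $g$-eigenvectors $u,v$, and $p$ such that $p(x)Y(u,x)v\in V[[x]]$. Define $B_{m,n},C_{l,j}\in\fA$ by
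\begin{gather*}
p(z-w)\phi(u,z)\phi(v,w)=\sum_{m,n}B_{m,n}e^{-mz-nw},\\
p(x)\phi(Y(u,x)v,w)=\sum_l\sum_{j\geq0}C_{l,j}\,x^je^{-lw}.
\end{gather*}
Each of them is a finite combination of words. We must show that
\begin{align}
C_{l,j}=\sum_m\frac{(-m)^j}{j!}B_{m,l-m}\label{goal}
\end{align}
on $W_h$. By \eqref{loc} and step 1, the sum is finite on each vector.

Let $y,y'$ be words such that $y'C_{l,j}y$ has degree $0$. Let $(u,z)$ and $(v,w)$ be adjacent insertions in $G_t$. The Fourier series of $p(z-w)G_t$ converges near $\re z=\re w$. Differentiate it $j$ times in $z$, set $z=w$, and use proposition \ref{torus}-(c). We obtain
\begin{align}
\omega_t(y'C_{l,j}y)=\sum_m\frac{(-m)^j}{j!}\,\omega_t(y'B_{m,l-m}y).\label{series}
\end{align}

Similarly, $\omega_t(y^*B_{m,l-m}^*B_{m,l-m}y)$ is a Fourier coefficient of a function $G_t$ from which two such poles have been removed. This function is holomorphic near the real torus on which the two variables of each pair have equal real parts. So, for fixed $t>0$, these coefficients decay exponentially in $|m|$. By proposition \ref{meas}-(b), the series
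\begin{align*}
\sum_m\frac{(-m)^j}{j!}\,e^{-th}\,d\mu_{y'B_{m,l-m}y}(h)
\end{align*}
therefore converges in total variation for each $t>0$.

By \eqref{series} and the uniqueness of Laplace transforms, its sum is $e^{-th}d\mu_{y'C_{l,j}y}(h)$. Passing to densities, we see that \eqref{series} holds with $\rho_h$ in place of $\omega_t$ for almost every $h$. Only countably many choices of $u,v,l,j,y,y'$ are needed. So \eqref{goal} holds on almost every $W_h$, which is thus a unitary $g$-twisted module.

Step 3. By construction, $\bk{x\xi_h|\xi_h}\,d\mu(h)=d\mu_x(h)$ for $x\in\fA(0)$. So \eqref{cyc} is proposition \ref{meas}-(a), and $\omega_t(x)=\tr(xe^{-t(L_0-c/24)})$ with absolute convergence. The first formula of the theorem now follows from \eqref{onept}.
\end{proof}

In particular, $V$ has a non-zero unitary $g$-twisted module for every unitary automorphism $g$. For $C_2$-cofinite VOAs and $g$ of finite order, the existence of twisted modules is due to \cite{DLM00}. For twisted representations of conformal nets, see \cite{Mug05}.

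Taking $v=\id$ gives the following.

\begin{co}\label{cardy}
Let $V$ and $g$ be as in theorem \ref{main}, and set $\chi_g(\beta)=\Tr_V(ge^{-\beta(L_0-c/24)})$. Then $t\mapsto e^{-tc/24}\chi_g(4\pi^2/t)$ is a strictly positive, completely monotone function on $(0,\infty)$. For $g=1$, let $h_0\geq0$ be the minimum of the support of $\mu$. Then
\begin{align*}
\lim_{\beta\downarrow0}\beta\log\chi_1(\beta)=\frac{\pi^2}6(c-24h_0),
\end{align*}
and there is a constant $C$ such that $\dim V(n)\leq Ce^{2\pi\sqrt{cn/6}}$ for all $n$.
\end{co}

\begin{proof}
The function in question is $\int e^{-th}d\mu(h)$, which gives the first two statements. It is bounded for $t\geq1$. So for $0<\beta\leq4\pi^2$,
\begin{align*}
\dim V(n)\leq e^{\beta n}\chi_1(\beta)\leq Ce^{\beta n+\pi^2c/(6\beta)}.
\end{align*}
For large $n$, take $\beta=\pi\sqrt{c/(6n)}$.
\end{proof}

We end with the theorem of Krauel-Miyamoto. The comparison of coefficients below follows their idea. Theorem \ref{main} takes the place of the regularity of $U$ and $V^c$.

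\begin{co}\label{km}
Let $U$ be a simple strongly local unitary VOA with $\Tr_Ue^{-\beta L_0}<\infty$ for all $\beta>0$. Let $V$ be a regular unitary subalgebra of $U$ with $V^{cc}=V$. Then every irreducible $V$-module is isomorphic to a $V$-submodule of a unitary $U$-module.
\end{co}

\begin{proof}
Write $L_0=L_0^V+L_0'$ and $c=c_V+c'$ for the parts coming from $V$ and $V^c$. Let $M_a$ be the irreducible $V$-modules, with $M_0=V$. By regularity, $U=\bigoplus_aM_a\otimes U_a$, where $L_0'\geq0$ acts on the multiplicity spaces $U_a$. By unitarity, $\ker L_0'=\ker L'_{-1}=V^{cc}=V$. So the functions $\chi'_a(\beta)=\Tr_{U_a}e^{-\beta(L_0'-c'/24)}$ satisfy $e^{-\beta c'/24}\chi_a'(\beta)\to\delta_{a,0}$ as $\beta\to\infty$.

Apply theorem \ref{main} to $U$ with $g=1$. If all insertions lie in $V$, then $F_\beta$ is the sum over $a$ of $\chi'_a(\beta)$ times the $n$-point trace function of $M_a$. By \cite{Zhu96}, these trace functions converge absolutely and transform under $\tau\mapsto-1/\tau$ by a constant matrix $(S_{a,b})$. Hence, for any $x\in\fA(0)$ built from modes of $V$,
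\begin{align}
\omega_t(x)=\sum_b\kappa_b(t)\,\Tr_{M_b}\big(xe^{-t(L_0^V-c_V/24)}\big),\qquad\kappa_b(t)=\sum_aS_{a,b}\,\chi'_a(4\pi^2/t).\label{kappa}
\end{align}
Fix $b$. Since $S_{0,b}\neq0$ by \cite{Hua08}, we can fix a small $t>0$ with $\kappa_b(t)\neq0$. Let $\lambda_b$ be the lowest weight of $M_b$. By the Jacobson density theorem, we can choose $x$ acting as $1$ on $M_b(\lambda_b)$ and as $0$ on $M_a(\lambda_b)$ for all $a\neq b$.

By regularity, each $W_h$ is a direct sum of copies of the $M_a$. Write $\xi_h=\sum_\lambda\xi_{h,\lambda}$ for the orthogonal decomposition into eigenvectors of $L_0^V$. The two Virasoro algebras act unitarily, with $L_1^V$ and $L_1'$ locally nilpotent. So $L_0^V$ and $L_0'$ have non-negative eigenvalues, and $0\leq\lambda\leq h$. For bounded $h$, the vector $\xi_{h,\lambda}$ is a fixed polynomial in $L_0^V$ applied to $\xi_h$, so the integrands below are measurable.

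Consider the two atomic measures whose masses at $\lambda$ are
\begin{align*}
\sum_a\kappa_a(t)\,e^{-t(\lambda-c_V/24)}\,\Tr_{M_a(\lambda)}x\qquad\text{and}\qquad\int\bk{x\xi_{h,\lambda}|\xi_{h,\lambda}}\,e^{-t(h-c/24)}\,d\mu(h).
\end{align*}
By \eqref{kappa} and theorem \ref{main}, both have $j$-th moment $\omega_t(x(L_0^V)^j)$. Both also have finite exponential moments of every order less than $t$. For the first measure this is Zhu's convergence. For the second, use $\lambda\leq h$, the bound $\sum_\lambda|\bk{x\xi_{h,\lambda}|\xi_{h,\lambda}}|\leq\|x\xi_h\|$, and the Cauchy-Schwarz inequality. So the two measures are equal.

The first measure has non-zero mass at $\lambda_b$. Hence $x\xi_{h,\lambda_b}\neq0$ for some $h$. By the choice of $x$, this $W_h$ contains a copy of $M_b$.
\end{proof}

\begin{rem}
For $U=V$, corollary \ref{km} says that all irreducible modules of a regular strongly local unitary VOA are unitarizable. This special case is contained in \cite{OAI26}, where the existence of the conformal net is also proved.
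\end{rem}

\begin{thebibliography}{999999}
\footnotesize

\bibitem[Bak16]{Bak16}
Bakalov, B., 2016. Twisted logarithmic modules of vertex algebras. Comm. Math. Phys., 345, pp.355-383.

\bibitem[BDL07]{BDL07}
Buchholz, D., D'Antoni, C. and Longo, R., 2007. Nuclearity and thermal states in conformal field theory. Comm. Math. Phys., 270, pp.267-293.

\bibitem[Bor92]{Bor92}
Borchers, H.-J., 1992. The CPT-theorem in two-dimensional theories of local observables. Comm. Math. Phys., 143, pp.315-332.

\bibitem[CKLW18]{CKLW18}
Carpi, S., Kawahigashi, Y., Longo, R. and Weiner, M., 2018. From vertex operator algebras to conformal nets and back. Mem. Amer. Math. Soc., 254(1213).

\bibitem[CR13]{CR13}
Creutzig, T. and Ridout, D., 2013. Logarithmic conformal field theory: beyond an introduction. J. Phys. A, 46, 494006.

\bibitem[DLM00]{DLM00}
Dong, C., Li, H. and Mason, G., 2000. Modular-invariance of trace functions in orbifold theory and generalized moonshine. Comm. Math. Phys., 214, pp.1-56.

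\bibitem[FILS78]{FILS78}
Fr\"ohlich, J., Israel, R., Lieb, E.H. and Simon, B., 1978. Phase transitions and reflection positivity. I. Comm. Math. Phys., 62, pp.1-34.

\bibitem[GF93]{GF93}
Gabbiani, F. and Fr\"ohlich, J., 1993. Operator algebras and conformal field theory. Comm. Math. Phys., 155, pp.569-640.

\bibitem[Gui20]{Gui20}
Gui, B., 2020. Regular vertex operator subalgebras and compressions of intertwining operators. J. Algebra, 564, pp.32-48.

\bibitem[Haa75]{Haa75}
Haagerup, U., 1975. The standard form of von Neumann algebras. Math. Scand., 37, pp.271-283.

\bibitem[Haa87]{Haa87}
Haagerup, U., 1987. Connes' bicentralizer problem and uniqueness of the injective factor of type III$_1$. Acta Math., 158, pp.95-148.

\bibitem[HT26]{HT26}
Henriques, A.G. and Tener, J.E., 2026. Integrable VOAs. arXiv:2612.14770.

\bibitem[Hua08]{Hua08}
Huang, Y.Z., 2008. Vertex operator algebras and the Verlinde conjecture. Commun. Contemp. Math., 10, pp.103-154.

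\bibitem[JL17]{JL17}
Jaffe, A. and Liu, Z., 2017. Planar para algebras, reflection positivity. Comm. Math. Phys., 352, pp.95-133.

\bibitem[KL05]{KL05}
Kawahigashi, Y. and Longo, R., 2005. Noncommutative spectral invariants and black hole entropy. Comm. Math. Phys., 257, pp.193-225.

\bibitem[KM15]{KM15}
Krauel, M. and Miyamoto, M., 2015. A modular invariance property of multivariable trace functions for regular vertex operator algebras. J. Algebra, 444, pp.124-142.

\bibitem[M\"ug05]{Mug05}
M\"uger, M., 2005. Conformal orbifold theories and braided crossed $G$-categories. Comm. Math. Phys., 260, pp.727-762.

\bibitem[OAI26]{OAI26}
OpenAI, 2026. Strongly rational unitary vertex operator algebras and conformal nets. Preprint, github.com/openai/math.

\bibitem[OS73]{OS73}
Osterwalder, K. and Schrader, R., 1973. Axioms for Euclidean Green's functions. Comm. Math. Phys., 31, pp.83-112.

\bibitem[Zhu96]{Zhu96}
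Zhu, Y., 1996. Modular invariance of characters of vertex operator algebras. J. Amer. Math. Soc., 9, pp.237-302.

\bibitem[ZZ01]{ZZ01}
Zamolodchikov, A. and Zamolodchikov, Al., 2001. Liouville field theory on a pseudosphere. arXiv:hep-th/0101152.

\end{thebibliography}
\end{document}
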